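\documentclass[reqno]{amsart}
\usepackage{mathtools, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{nota}[thm]{Notation}

\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\A{\mathbb{A}}
\newcommand\Sph{\mathbb{S}}
\newcommand\Pol{\mathcal{P}}
\newcommand\Quad{\mathcal{Q}}
\newcommand\Tan{\mathbf{T}}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\hgt{ht}

\title[The Algebraic Isometric Embedding Theorem]{The Isometric Embedding Theorem for Real Algebraic Varieties and Nash Manifolds}
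\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an algebraic form of Nash's embedding theorem: every polynomial Riemannian metric on a real affine variety with compact real locus, singular or not, is induced by a polynomial closed embedding into Euclidean space. The dimension of the target is bounded independently of the metric and of the degrees of the equations. We deduce that compact Nash manifolds with Nash metrics have Nash isometric embeddings, and that smooth isometric immersions become limits of algebraic ones after adding a bounded number of dimensions.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Nash's embedding theorem shows that abstract Riemannian manifolds are no more general than submanifolds of Euclidean space. In the compact case, \cite[Theorem 2]{Nash56} gives the following:
\begin{thm*}[Nash embedding theorem]
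Let $g$ be a smooth Riemannian metric on a closed manifold $M$ of dimension $n$, and let $N = n(3n+11)/2$. Then there is a smooth embedding $f : M \to \R^N$ such that
\[
g = df_1^2 + \dotsb + df_N^2.
\]
\end{thm*}

By another theorem of Nash \cite{Nash52}, completed by Tognoli \cite{Tognoli}, $M$ is diffeomorphic to a nonsingular real algebraic set. It is natural to ask whether the two theorems can be combined: if the manifold and the metric are algebraic, can the isometric embedding be chosen algebraic? Approximating a smooth solution by polynomials destroys the equation, and the general constructions of exact solutions all pass to a limit. As far as we know the question has remained open, even when algebraic functions are allowed in place of polynomials. Our main result, which is proved as Theorem~\ref{thm:poly}, answers it with polynomials:

\begin{thmX}[Polynomial isometric embedding theorem] \label{thmX:poly}
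For every $m$ there is an integer $N$ with the following property. Let $X \subseteq \A^m_\R$ be a closed subscheme such that $X(\R)$ is compact, and let $g$ be a global section of $\Sym^2 \Omega_{X/\R}$ that is positive definite\footnote{At a singular point, this refers to the Zariski tangent space. The condition is clearly necessary for the conclusion.} at every real point. Then there is a closed embedding $f : X \to \A^N_\R$ such that
\[
g = df_1^2 + \dotsb + df_N^2
\]
as sections of $\Sym^2 \Omega_{X/\R}$.
\end{thmX}

If $X$ is smooth of dimension $n$, one can take $m = 2n+1$, so that $N$ depends only on $n$. For Nash (that is, smooth semialgebraic) manifolds and maps, Theorem~\ref{thm:nash} gives an explicit bound:

\begin{thmX}[Semialgebraic isometric embedding theorem] \label{thmX:nash}
Let $M$ be a Nash manifold of dimension $n$ with a Nash Riemannian metric, and let $N = (2n+3)^6 \, 4^{2n+3}$. Then every compact subset of $M$ has an open semialgebraic neighbourhood that admits a Nash isometric embedding into $\R^N$.

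In particular, if $M$ is compact, then $M$ admits a Nash isometric embedding into $\R^N$.
\end{thmX}

Compactness is needed in both statements: every ball in the hyperbolic plane has a Nash isometric embedding, but the whole plane has none (Example~\ref{exa:hyperbolic}). We also prove that smooth isometric immersions are $C^\infty$-limits of polynomial ones after adding a bounded number of dimensions (Theorem~\ref{thm:approx}), and we give an equivariant version of Theorem~\ref{thmX:poly} (Corollary~\ref{cor:equivariant}). Our values of $N$ are much larger than in the smooth theory. We do not know whether a bound that is polynomial in $n$ holds.

Our results relate to earlier work on isometric embeddings as follows:
\begin{enumerate}

\item Real analytic metrics are induced by real analytic maps. This is due to Janet and Cartan locally \cite{Janet,Cartan}, and to Nash and Greene--Jacobowitz on compact manifolds \cite{Nash66,GJ}. These solutions come from the Cauchy--Kovalevskaya theorem or from an infinite iteration, neither of which preserves algebraicity.

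\item In the smooth category, the dimension of the target was lowered by Gromov \cite{PDR} and G\"unther \cite{Gunther}, and immersions of closed surfaces into $\R^4$ are constructed in the recent preprint \cite{OpenAI}. We only use Nash's original theorem, and only to produce approximate solutions.

\item The closest precedent we know is Moore's theorem \cite{Moore} that a compact homogeneous Riemannian manifold is isometric to an orbit in an orthogonal representation. Such an embedding is automatically algebraic. In that case the relevant metrics lie in a finite-dimensional space from the outset. Moore and Schlafly \cite{MS} later treated arbitrary actions of compact groups, using Nash's implicit function theorem.

\item With an indefinite target, the algebraic problem is elementary. The identity
\[
2a \, db \, dc = d(ab)\,dc + d(ac)\,db - da\,d(bc)
\]
shows that every section of $\Sym^2 \Omega_{X/\R}$ is a sum of terms $\pm df^2$. The difficulty lies in the signs.

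\end{enumerate}

Theorem~\ref{thmX:poly} can also be read as a Positivstellensatz, and it has the following antecedents in real algebra:
\begin{enumerate}

\item Schm\"udgen \cite{Schmudgen} proved that a polynomial function on $X$ that is positive on the compact set $X(\R)$ is a sum of squares. Matrix versions of this result, such as \cite{SH}, express $g$ as a sum of squares of $1$-forms. Theorem~\ref{thmX:poly} says that these $1$-forms can be taken to be exact.

\item Quillen \cite{Quillen} and Catlin--D'Angelo \cite{CD} proved Hermitian analogs, which yield isometric embeddings of holomorphic bundles. These involve no differential equation.

\item Bounds on the number of squares that depend only on the dimension go back to Pfister \cite{Pfister}. We use Mah\'e's bound for rings \cite{Mahe}, together with the argument of Berr and W\"ormann \cite{BW} for Schm\"udgen's theorem. The device of adding squares of high degree in order to absorb a perturbation appears in the work of Lasserre and Netzer \cite{LN}.

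\end{enumerate}

The proof of Theorem~\ref{thmX:poly} has three steps:
\begin{enumerate}

\item We embed $X$ into a sphere of bounded dimension (Proposition~\ref{prp:sphere}). After subtracting an approximate solution and rescaling, it remains to realize a polynomial metric $g_0 + h$ on the sphere, where $g_0$ is fixed and $h$ is small, but of uncontrolled degree.

\item We replace Nash's twist $\lambda^{-1} a \, (\cos \lambda y, \sin \lambda y)$ from \cite{Nash54,Nash56} by a polynomial map on the sphere (Lemma~\ref{lem:twist}). Like Nash's twist, it induces $a^2 dy^2$ up to an error of size $\lambda^{-2}$. The degree of the map grows with $\lambda$, but the degree of the error is at most that of $a^2$.

\item Removing the error is therefore a finite-dimensional problem, and we solve it with Brouwer's fixed point theorem (Theorem~\ref{thm:open}). For this we need estimates that are independent of the degree, and these come from division by Chebyshev polynomials.

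\end{enumerate}

\subsection{Outline}

The sections depend on each other as follows:
\begin{itemize}

\item Section~\ref{S:prelim} defines metrics on affine schemes and the norm used in all of our estimates.

\item Section~\ref{S:squares} concerns sums of squares of functions. Its fixed point statement, Proposition~\ref{prp:fixed}, is used both for the reduction to spheres and for the removal of the error.

\item Section~\ref{S:spheres} contains the main construction, on the sphere.

\item Section~\ref{S:applications} derives the embedding and approximation theorems, and Appendix~\ref{S:growth} gives an obstruction in the noncompact case.

\end{itemize}

\subsubsection*{The role of singular points}
Singular schemes are useful even if one only cares about manifolds. The obvious way to put a compact domain $\{P \geq 0\}$ inside a compact variety is to form the double $t^2 = P$, but then the metric degenerates along the fold. If we use the cuspidal double $t^2 = P^3$ instead, then $dt^2 - \frac94 P\,dP^2$ vanishes away from the cuspidal edge, and on the edge it is positive in the additional tangent direction. Adding it to the metric restores positivity. This is how Theorem~\ref{thmX:nash} is proved for compact subsets of noncompact manifolds.

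\subsection{Notations and Conventions}

\begin{enumerate}

\item All schemes are affine and of finite type over $\R$. We write $\mathcal O(X)$ for the coordinate ring of $X$, and call its elements polynomial functions. The Zariski tangent space at $\xi \in X(\R)$ is $\Tan_\xi X$.

\item For a tuple of functions $f = (f_1, \dotsc, f_N)$, we write $|f|^2 = \sum_i f_i^2$ and $|df|^2 = \sum_i df_i^2$. Products of $1$-forms are symmetric products. Tuples may be padded with zeros.

\item We write $\Pol = \R[x_1, \dotsc, x_m]$, and $\Pol_D$ for the subspace of polynomials of total degree at most $D$. \emph{The cube} is $[-1,1]^m$, and $\Sph^{m-1} \subseteq \A^m$ is the scheme $|x|^2 = 1$. From Section~\ref{S:squares} on, we assume $m \geq 2$.

\item A sequence $(\epsilon_e)_{e \geq 1}$ is \emph{rapidly decreasing} if it is $O(e^{-k})$ for every $k$.

\item A Nash manifold is a semialgebraic smooth submanifold of some $\R^p$, and a Nash map is a semialgebraic smooth map; see \cite{BCR}. A Riemannian metric is Nash if its quadratic form is a Nash function on the tangent bundle.

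\end{enumerate}

\section{Preliminaries} \label{S:prelim}

\subsection{Metrics on Affine Schemes}

\begin{defn}
For a scheme $X$, write $\Quad(X)$ for the module of global sections of $\Sym^2 \Omega_{X/\R}$. An element $g \in \Quad(X)$ defines a quadratic form on $\Tan_\xi X$ for each $\xi \in X(\R)$, and we call $g$ a \emph{metric} if all of these forms are positive definite. A morphism $f : X \to \A^N$ is \emph{isometric} for $g$ if $|df|^2 = g$ in $\Quad(X)$.
\end{defn}

If $X \subseteq \A^m$ is defined by $F_1, \dotsc, F_k \in \Pol$, then the restriction $\Quad(\A^m) \to \Quad(X)$ is surjective. It kills the finitely many elements
\begin{equation} \label{eqn:relations}
F_j \, dx_a \, dx_b, \qquad dF_j \, dx_a.
\end{equation}

\begin{lem} \label{lem:extend}
Every metric on a closed subscheme $X \subseteq \A^m$ is the restriction of an element of $\Quad(\A^m)$ that is positive definite at every point of the cube.
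\begin{proof}
Let $g'$ be any lift of the metric, and put $\theta = \sum_j (dF_j^2 + F_j^2 |dx|^2)$, which restricts to zero on $X$. Regard $g'$ and $\theta$ as continuous functions on the compact set of pairs $(\xi, v)$, where $\xi$ is in the cube and $v \in \R^m$ is a unit vector. Then $\theta \geq 0$, and $\theta$ vanishes only when $\xi \in X(\R)$ and $v \in \Tan_\xi X$, in which case $g' > 0$. Hence $\theta$ has a positive lower bound on the compact set $\{g' \leq 0\}$, and $g' + C\theta > 0$ for large $C$.
\end{proof}
\end{lem}

\begin{lem} \label{lem:smooth division}
Suppose that $X \subseteq \A^m$ is smooth at its real points. If a smooth symmetric $2$-tensor on $\R^m$ pulls back to zero on the submanifold $X(\R)$, then it is a linear combination of the elements \eqref{eqn:relations} with coefficients in $C^\infty(\R^m)$.
\begin{proof}
By a partition of unity, the statement is local on $\R^m$. It is clear near a point where some $F_j$ is nonzero. Near a point of $X(\R)$, some of the $F_j$ form part of a smooth coordinate system and have $X(\R)$ as their zero set. In these coordinates, the terms of the tensor that involve one of these $dF_j$ have the required form. The coefficients of the remaining terms vanish on $X(\R)$, so by Hadamard's lemma they are smooth linear combinations of these $F_j$.
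\end{proof}
\end{lem}

We will use the standard fact that a smooth affine scheme of dimension $n$ over an infinite field has a closed embedding into $\A^{2n+1}$; see \cite{Srinivas}. Recall that a regular function on a real algebraic set is a quotient of polynomials whose denominator has no zeros on the set.

\begin{lem} \label{lem:model}
Let $V$ be a finite disjoint union of nonsingular real algebraic sets of dimension $n$, and fix finitely many regular functions on $V$. Then $V$ is biregularly isomorphic to $Y(\R)$ for a smooth closed subscheme $Y \subseteq \A^{2n+1}$ on which these functions are polynomial.
\begin{proof}
By the fact just recalled, it is enough to find a smooth affine model of dimension $n$ for each of the algebraic sets. Start with the spectrum of its ring of polynomial functions, which is smooth at its real points. Invert the denominators of the given functions, and invert the sum of the squares of a set of generators for the ideal of the singular locus. This removes no real point, and the resulting scheme is smooth.
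\end{proof}
\end{lem}

\subsection{Chebyshev Expansions}

The Chebyshev polynomials are defined by $T_k(\cos\phi) = \cos k\phi$ and $U_{k-1}(\cos\phi) \sin\phi = \sin k\phi$. They have degrees $k$ and $k-1$, and satisfy
\begin{equation} \label{eqn:cheb}
2 T_j T_k = T_{j+k} + T_{|j-k|}, \qquad T_k' = k U_{k-1}, \qquad U_{k-1} = \sum_{j=0}^{k-1} T_{|k-1-2j|},
\end{equation}
as well as
\begin{equation} \label{eqn:pell}
1 - T_k(t)^2 = (1 - t^2)\, U_{k-1}(t)^2.
\end{equation}
For $\kappa \in \N^m$, write $T_\kappa = \prod_i T_{\kappa_i}(x_i)$ and $|\kappa| = \sum_i \kappa_i$. The $T_\kappa$ with $|\kappa| \leq D$ form a basis of $\Pol_D$.

If $F$ is a smooth function on $\R^m$, then $F(\cos\phi_1, \dotsc, \cos\phi_m)$ is a smooth function on a torus that is even in each variable. Its Fourier series gives an expansion $F = \sum_\kappa F_\kappa T_\kappa$ on the cube, whose coefficients $F_\kappa \in \R$ decay faster than any power of $|\kappa|$.

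\begin{nota}
For such a function $F$, we write
\[
\|F\| = \sum_\kappa |F_\kappa|, \qquad F^{[e]} = \sum_{|\kappa| \leq e} F_\kappa T_\kappa \in \Pol_e.
\]
Both depend only on the restriction of $F$ to the cube. Maps to $\R^q$ are truncated componentwise.
\end{nota}

\begin{lem} \label{lem:norm}
Let $F, G$ be smooth functions on $\R^m$.
\begin{enumerate}
\item We have $|F| \leq \|F\|$ on the cube, and $\|FG\| \leq \|F\| \, \|G\|$.
\item We have $\|U_{k-1}(x_i)\| = k$, and $\|\partial_i p\| \leq D^2 \|p\|$ for $p \in \Pol_D$.
\item For every multi-index $\mu$, the sequence $\|\partial^\mu (F - F^{[e]})\|$ is rapidly decreasing.
\end{enumerate}
\begin{proof}
The first two statements follow from \eqref{eqn:cheb} and the bound $|T_\kappa| \leq 1$ on the cube. They give $\|\partial^\mu T_\kappa\| \leq |\kappa|^{2|\mu|}$ for $\kappa \neq 0$. Hence the expansion of $F$ can be differentiated term by term, and the norm in the third statement is at most $\sum_{|\kappa| > e} |\kappa|^{2|\mu|} |F_\kappa|$.
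\end{proof}
\end{lem}

\begin{nota} \label{nota:tensors}
Let $s = m(m+1)/2$, and let $y_1, \dotsc, y_s$ be the linear forms $x_a$ and $(x_a + x_b)/\sqrt2$ for $a < b$. Each has Euclidean length one. Every symmetric $2$-tensor on $\R^m$ is uniquely of the form $h = \sum_l h_l \, dy_l^2$. For smooth $h$ we put $\|h\| = \max_l \|h_l\|$, and we say that $h$ has \emph{degree at most $D$} if every $h_l$ lies in $\Pol_D$. Finally, we set
\[
g_0 = dy_1^2 + \dotsb + dy_s^2.
\]
\end{nota}

Each $dx_a \, dx_b$ is a combination of the $dy_l^2$ with constant coefficients of absolute value at most one. Therefore
\begin{equation} \label{eqn:product}
\|dF \, dG\| \leq \Big( \sum_a \|\partial_a F\| \Big) \Big( \sum_b \|\partial_b G\| \Big).
\end{equation}

\begin{cor} \label{cor:truncate}
For every smooth map $u : \R^m \to \R^q$, the norm of $|du|^2 - |du^{[e]}|^2$ is rapidly decreasing.
\begin{proof}
This tensor is $\sum_i d(u_i - u_i^{[e]}) \, d(u_i + u_i^{[e]})$, so we can apply \eqref{eqn:product} and Lemma~\ref{lem:norm}(3).
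\end{proof}
\end{cor}

\section{Basic Techniques for Producing Sums of Squares} \label{S:squares}

\subsection{Perturbing a Sum of Squares} \label{S:perturb}

In every degree that is a multiple of $m$, we will exhibit a sum of squares that can absorb any small perturbation. Neither the number of squares nor the permitted size of the perturbation depends on the degree.

\begin{nota} \label{nota:b}
Fix an integer $e \geq 1$, and put $D = me$. Let $\Lambda = \{\alpha \in \N^m : |\alpha| \leq m\}$, which has $L = \binom{2m}{m} \leq 4^m$ elements. For $\alpha \in \Lambda$, put
\[
b_\alpha = \prod_{i=1}^m T_e(x_i)^{\alpha_i}.
\]
Then $b_\alpha \in \Pol_D$ and $\|b_\alpha\| \leq 1$. Let $\mathcal B$ be the set of families $(a_\alpha)_{\alpha \in \Lambda}$ in $\Pol_D$ such that
\[
\sum_\alpha \|a_\alpha - b_\alpha\| \leq 9^{-m}.
\]
This is a compact convex subset of a finite-dimensional vector space.
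\end{nota}

\begin{prp} \label{prp:fixed}
Let $k \geq 1$, and let $\Psi_1, \dotsc, \Psi_k : \mathcal B^k \to \Pol_{2D}$ be continuous maps whose values have norm at most $81^{-m}$. Then there is a point $a = (a_{l,\alpha}) \in \mathcal B^k$ such that
\[
\sum_\alpha a_{l,\alpha}^2 = \sum_\alpha b_\alpha^2 + \Psi_l(a) \qquad \text{for } 1 \leq l \leq k.
\]
\end{prp}

The proof rests on a bounded right inverse for the linearized equation:

\begin{lem} \label{lem:division}
There are linear maps $R_\alpha : \Pol_{2D} \to \Pol_D$, for $\alpha \in \Lambda$, such that every $p \in \Pol_{2D}$ satisfies
\[
p = \sum_\alpha b_\alpha R_\alpha(p), \qquad \sum_\alpha \|R_\alpha(p)\| \leq 9^m \|p\|.
\]
\begin{proof}
For $\kappa \in \N^m$, put $\hgt(\kappa) = \sum_i \lfloor \kappa_i / e \rfloor$. We claim that if $\alpha \in \Lambda$ and $e|\alpha| + |\kappa| \leq 2D$, then
\[
b_\alpha T_\kappa = \sum_{\beta \in \Lambda} b_\beta \, p_\beta \quad \text{for some } p_\beta \in \Pol_D \text{ with } \sum_\beta \|p_\beta\| \leq 3^{\hgt(\kappa)}.
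\]
We argue by induction on $\hgt(\kappa)$. If $|\kappa| \leq D$, take $p_\alpha = T_\kappa$ and let the other $p_\beta$ be zero. Otherwise $|\kappa| > me$, so $\kappa_i > e$ for some $i$. Moreover $e|\alpha| < D$, so the multi-index $\alpha'$ obtained by increasing $\alpha_i$ by one is still in $\Lambda$. By \eqref{eqn:cheb},
\[
b_\alpha T_\kappa = 2 b_{\alpha'} T_{\kappa'} - b_\alpha T_{\kappa''},
\]
where $\kappa'$ and $\kappa''$ are obtained by replacing $\kappa_i$ with $\kappa_i - e$ and $|\kappa_i - 2e|$ respectively. Both pairs $(\alpha', \kappa')$ and $(\alpha, \kappa'')$ satisfy the hypothesis of the claim. Clearly $\hgt(\kappa') < \hgt(\kappa)$. The same holds for $\kappa''$: either $\kappa_i \geq 2e$, or else $|\kappa_i - 2e| < e < \kappa_i$. The claim follows from the inductive hypothesis.

Now take $\alpha = 0$. For $|\kappa| \leq 2D$ we have $\hgt(\kappa) \leq 2m$, so the claim provides values $R_\beta(T_\kappa)$ of total norm at most $3^{2m}$. Extend by linearity.
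\end{proof}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prp:fixed}]
Put $\rho = 9^{-m}$. Given $a \in \mathcal B^k$, write $\zeta_{l,\alpha} = a_{l,\alpha} - b_\alpha$, and define
\[
a'_{l,\alpha} = b_\alpha + \frac12 R_\alpha \Big( \Psi_l(a) - \sum_\beta \zeta_{l,\beta}^2 \Big).
\]
The argument of $R_\alpha$ lies in $\Pol_{2D}$ and has norm at most $2\rho^2$. By Lemma~\ref{lem:division}, $\sum_\alpha \|a'_{l,\alpha} - b_\alpha\| \leq \rho$. Thus $a \mapsto a'$ is a continuous self-map of $\mathcal B^k$, and it has a fixed point by Brouwer's theorem. At a fixed point,
\[
2 \sum_\alpha b_\alpha \zeta_{l,\alpha} = \Psi_l(a) - \sum_\alpha \zeta_{l,\alpha}^2,
\]
which is the desired equation.
\end{proof}

On the sphere, the sum $\sum_\alpha b_\alpha^2$ can be completed to a constant without raising the degree:

\begin{lem} \label{lem:complete}
There is an identity
\[
L = \sum_{\alpha \in \Lambda} b_\alpha^2 + \sum_{j \in J} c_j^2 + (1 - |x|^2) \sum_{j \in J'} (c'_j)^2
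\]
in $\Pol$, where $|J| \leq m(m-1)L$ and $|J'| \leq mL$, and where $c_j \in \Pol_D$ and $\|c_j\| \leq e$ for all $j \in J$.
\begin{proof}
Write $b_\alpha = t_1 \dotsm t_r$, where $r = |\alpha| \leq m$ and $t_k = T_e(x_{i_k})$. Telescoping and using \eqref{eqn:pell}, we get
\[
1 - b_\alpha^2 = \sum_{k=1}^r (1 - x_{i_k}^2) \big( t_1 \dotsm t_{k-1} \, U_{e-1}(x_{i_k}) \big)^2.
\]
Each polynomial that is squared here has degree at most $D - 1$ and norm at most $e$. Substitute $1 - x_i^2 = \sum_{a \neq i} x_a^2 + (1 - |x|^2)$, and sum over $\alpha$.
\end{proof}
\end{lem}

\begin{cor} \label{cor:ball}
For every $\tau \in \Pol$, there is a real number $C > 0$ such that $C - \tau = \sigma_0 + (1 - |x|^2)\sigma_1$, where $\sigma_0$ and $\sigma_1$ are sums of at most $m^2 4^m$ squares in $\Pol$.
\begin{proof}
Choose $e$ with $\tau \in \Pol_{2D}$, and $\epsilon > 0$ with $\epsilon \|\tau\| \leq 81^{-m}$. Proposition~\ref{prp:fixed}, applied to a single constant map, writes $\sum_\alpha b_\alpha^2 - \epsilon\tau$ as a sum of $L$ squares. By Lemma~\ref{lem:complete}, we may take $C = L/\epsilon$.
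\end{proof}
\end{cor}

\subsection{Reducing to Spheres}

\begin{prp} \label{prp:sphere}
For every $m$ there is an integer $\bar m$ such that each closed subscheme $X \subseteq \A^m$ with $X(\R)$ compact has a closed embedding into $\Sph^{\bar m - 1}$.
\end{prp}

Without the bound on the dimension, this follows from Schm\"udgen's theorem. To get the bound, we count the squares in the argument of Berr and W\"ormann \cite{BW}, using Corollary~\ref{cor:ball} and the following result from \cite{Mahe}:

\begin{thm}[Mah\'e] \label{thm:mahe}
For every $d$ there is an integer $\ell(d)$ with the following property. If $B$ is a finitely generated $\R$-algebra of dimension at most $d$ with no real points, then $-1$ is a sum of $\ell(d)$ squares in $B$.\footnote{Nilpotent elements make no difference here, since $1 + \nu$ is the square of a unit whenever $\nu$ is nilpotent.}
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prp:sphere}]
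Let $A = \mathcal O(X)$. After rescaling the coordinates, we may assume that $p = 1 - |x|^2$ is positive on $X(\R)$. In this proof, we call an element of $A$ \emph{short} if it is a sum of squares whose number is bounded in terms of $m$ alone. The sum and the product of two short elements are short.

The algebra $A[t]/(t^2 + p)$ has dimension at most $m$ and no real points. By Theorem~\ref{thm:mahe}, it contains an identity $-1 = \sum_j (u_j + t v_j)^2$ with $\ell(m)$ terms, where $u_j, v_j \in A$. Taking the coefficient of $1$ in the $A$-basis $1, t$, we find that
\[
1 + \tau = p\sigma,
\]
where $\tau = \sum_j u_j^2$ and $\sigma = \sum_j v_j^2$ are short. In particular $(1 + \tau) p = p^2 \sigma$ is short.

Applying Corollary~\ref{cor:ball} to a lift of $\tau$ gives $C - \tau = \sigma_0 + p\sigma_1$ with $\sigma_0, \sigma_1$ short. Hence $(1 + \tau)(C - \tau)$ is short, and therefore so is
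\[
(1 + \tau)(C - \tau) + (\tau - C/2)^2 = C' - \tau, \qquad \text{where } C' = C + C^2/4.
\]
It follows that
\[
(C' - \tau) + (1 + \tau)p + \tau |x|^2 = C' + 1 - |x|^2
\]
is short. Write it as $|w|^2$, where the length of the tuple $w$ depends only on $m$. Then $(x, w)/\sqrt{C' + 1}$ is the required embedding.
\end{proof}

\section{Realizing Metrics on Spheres} \label{S:spheres}

The following theorem takes the place of Nash's implicit function theorem. Recall $g_0$ from Notation~\ref{nota:tensors}.

\begin{thm} \label{thm:open}
There is a $\delta > 0$, depending only on $m$, with the following property. Let $e \geq 1$, and let $h \in \Quad(\A^m)$ have degree at most $e$ and norm at most $\delta$. Then there is a tuple $v$ of at most $\frac34 m^6 4^m$ polynomials such that
\begin{enumerate}

\item $|dv|^2 = g_0 + h$ in $\Quad(\Sph^{m-1})$, and

\item for every $k \geq 0$, the partial derivatives of order at most $k$ of the components of $v$ are bounded on $\Sph^{m-1}(\R)$ by $C_{m,k} \, e^{6k+4}$, where $C_{m,k}$ depends only on $m$ and $k$.

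\end{enumerate}
\end{thm}

The second property is only needed for the approximation theorem. We first construct the twists, and then prove Theorem~\ref{thm:open} in Section~\ref{S:absorb}.

\subsection{Polynomial Twists}

\begin{defn} \label{defn:twist}
Let $(y, z) = (y, z_1, \dotsc, z_{m-1})$ be an orthonormal system of linear coordinates on $\R^m$, and let $\lambda \geq 1$ be an integer. The \emph{twist of frequency $\lambda$} along $y$ is the tuple of polynomials
\[
\gamma = \Big( T_\lambda(y) \, z, \ \tfrac{1}{\sqrt2} \, U_{\lambda-1}(y) \, |z|^2, \ \tfrac{1}{\sqrt2} \, U_{\lambda-1}(y) \, z \otimes z \Big),
\]
where $z \otimes z = (z_i z_j)_{i,j}$. It has $m + (m-1)^2 \leq m^2$ components.
\end{defn}

\begin{lem} \label{lem:twist}
For every $p \in \Pol$, we have the following identity in $\Quad(\Sph^{m-1})$:
\[
|d(p\gamma)|^2 = \lambda^2 p^2 \, dy^2 + |d(pz)|^2.
\]
\begin{proof}
The scheme $\Sph^{m-1}$ is smooth and integral, and its real points with $z \neq 0$ are Zariski dense, so it is enough to check the identity on this open subset of the real sphere. There we can write $y = \cos\phi$ and $z = \omega \sin\phi$, with $0 < \phi < \pi$ and $|\omega| = 1$. Put $\omega' = (1, \omega \otimes \omega)/\sqrt2$. Since $\omega \cdot d\omega = 0$, we have
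\[
|\omega'| = 1, \qquad |d\omega'|^2 = \tfrac12 |d\omega \otimes \omega + \omega \otimes d\omega|^2 = |d\omega|^2.
\]
By the definition of the Chebyshev polynomials, $\gamma = \nu \sin\phi$, where
\[
\nu = (\omega \cos\lambda\phi, \ \omega' \sin\lambda\phi).
\]
Now $|\nu| = 1$ and $|d\nu|^2 = \lambda^2 d\phi^2 + |d\omega|^2$. Therefore $|\gamma|^2 = |z|^2$, and
\[
|d\gamma|^2 = (d\sin\phi)^2 + \sin^2\phi \, |d\omega|^2 + \lambda^2 \sin^2\phi \, d\phi^2 = |dz|^2 + \lambda^2 dy^2.
\]
For any tuple $w$, the Leibniz rule gives $|d(pw)|^2 = |w|^2 dp^2 + p \, dp \, d(|w|^2) + p^2 |dw|^2$. We conclude by comparing the cases $w = \gamma$ and $w = z$.
\end{proof}
\end{lem}

\begin{rmk} \label{rmk:degree}
The term $|d(pz)|^2 \in \Quad(\A^m)$ does not depend on $\lambda$. If $p \in \Pol_D$, then it has degree at most $2D$, because the partial derivatives of $pz_i$ lie in $\Pol_D$.
\end{rmk}

\subsection{Absorbing the Error} \label{S:absorb}

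\begin{proof}[Proof of Theorem~\ref{thm:open}]
We use Notation~\ref{nota:b} for the given $e$, along with the polynomials $c_j$, $j \in J$, of Lemma~\ref{lem:complete}. Put $\delta = 81^{-m}/(2L)$. Complete each $y_l$ to an orthonormal system of coordinates $(y_l, z_l)$, where $z_l$ is a tuple of $m-1$ linear forms chosen once and for all.

For $a \in \mathcal B^s$, define polynomials $E_1(a), \dotsc, E_s(a)$ by the following identity in $\Quad(\A^m)$:
\[
\sum_{l=1}^s E_l(a) \, dy_l^2 = \sum_{l=1}^s \Big( \sum_{\alpha \in \Lambda} |d(a_{l,\alpha} z_l)|^2 + \sum_{j \in J} |d(c_j z_l)|^2 \Big).
\]
By Remark~\ref{rmk:degree}, each $E_l$ is a continuous map $\mathcal B^s \to \Pol_{2D}$. The polynomials $a_{l,\alpha}$ and $c_j$ lie in $\Pol_D$ and have norm at most $2e \leq D$, and their number is bounded in terms of $m$. Hence Lemma~\ref{lem:norm} and \eqref{eqn:product} give $\|E_l(a)\| \leq C_1 D^6$, where $C_1$ depends only on $m$.

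Choose a positive integer $C_2$, depending only on $m$, such that $C_1 / C_2^2 \leq 81^{-m}/2$. Put $\lambda = C_2 D^3$ and
\[
\Psi_l(a) = L h_l - \lambda^{-2} E_l(a).
\]
Then $\Psi_l(a) \in \Pol_{2D}$ and $\|\Psi_l(a)\| \leq 81^{-m}$. Let $a \in \mathcal B^s$ be a point provided by Proposition~\ref{prp:fixed}. By Lemma~\ref{lem:complete}, for each $l$ we have
\begin{equation} \label{eqn:solved}
\sum_{\alpha \in \Lambda} a_{l,\alpha}^2 + \sum_{j \in J} c_j^2 = L + L h_l - \lambda^{-2} E_l(a) \quad \text{in } \mathcal O(\Sph^{m-1}).
\end{equation}

Let $\gamma_l$ be the twist of frequency $\lambda$ along $y_l$. Define $v$ to be the concatenation of all the tuples $a_{l,\alpha}\gamma_l$ and $c_j \gamma_l$, divided by $\lambda\sqrt L$. By Lemma~\ref{lem:twist} and \eqref{eqn:solved}, in $\Quad(\Sph^{m-1})$ we have
\[
L \, |dv|^2 = \sum_l \Big( \sum_\alpha a_{l,\alpha}^2 + \sum_j c_j^2 + \lambda^{-2} E_l(a) \Big) dy_l^2 = L (g_0 + h).
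\]
This proves (1). Since $s \leq \frac34 m^2$ and $L + |J| \leq m^2 4^m$, the tuple $v$ has at most $\frac34 m^6 4^m$ components.

For (2), note that up to a constant of absolute value at most one, each component of $v$ is a product of three factors. The first is an element of $\Pol_D$ of norm at most $D$. By Lemma~\ref{lem:norm}, its partial derivatives of order $i$ are bounded by $D^{2i+1}$ on the cube, which contains the real sphere. The second is one of finitely many fixed polynomials of degree at most two. The third is $T_\lambda(y_l)$ or $U_{\lambda-1}(y_l)$. We have $|y_l| \leq 1$ on the real sphere, and by Lemma~\ref{lem:norm} in one variable, the $i$-th derivatives of $T_\lambda$ and $U_{\lambda-1}$ are bounded by $\lambda^{2i+1}$ on $[-1,1]$. Since $D = me$ and $\lambda = C_2 D^3$, the Leibniz rule gives (2).
\end{proof}

\section{Applications to Isometric Embeddings} \label{S:applications}

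\subsection{Polynomial Embeddings}

We can now prove Theorem~\ref{thmX:poly} in the following more precise form:

\begin{thm} \label{thm:poly}
Let $g$ be a metric on a scheme $X$.
\begin{enumerate}

\item If $X$ is a closed subscheme of $\Sph^{m-1}$, then it has an isometric closed embedding into $\A^N$ for $N = m^6 4^m$.

\item If $X$ is a closed subscheme of $\A^m$ and $X(\R)$ is compact, then it has an isometric closed embedding into $\A^N$ for $N = \bar m^6 4^{\bar m}$, where $\bar m$ is as in Proposition~\ref{prp:sphere}.

\end{enumerate}
\begin{proof}
By Proposition~\ref{prp:sphere}, the second statement follows from the first.

Let $\tilde g \in \Quad(\A^m)$ be a lift of $g$ that is positive definite on the cube (Lemma~\ref{lem:extend}). Choose $\eta > 0$ so small that
\[
g_1 = \tilde g - \eta |dx|^2 - \eta g_0
\]
is still positive definite on the cube. Using a cutoff function, we find a smooth Riemannian metric on a large torus $\R^m / r\mathbb Z^m$ that agrees with $g_1$ on the cube. The Nash embedding theorem then gives a smooth map $u : \R^m \to \R^{m(3m+11)/2}$ with $|du|^2 = g_1$ on the cube.

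By Corollary~\ref{cor:truncate}, for large $e$ the polynomial tensor
\[
h = \eta^{-1} \big( g_1 - |du^{[e]}|^2 \big)
\]
has norm at most $\delta$. Since $\delta$ does not depend on the degree of $h$, Theorem~\ref{thm:open} gives a tuple $v$ with $|dv|^2 = g_0 + h$ on $\Sph^{m-1}$. Put
\[
f = \big( \sqrt\eta \, x, \ u^{[e]}, \ \sqrt\eta \, v \big).
\]
Then $|df|^2 = \tilde g$ in $\Quad(\Sph^{m-1})$, so $|df|^2 = g$ in $\Quad(X)$. The first $m$ components of $f$ generate $\mathcal O(X)$, so $f$ is a closed embedding. Finally, $m + m(3m+11)/2 \leq \frac14 m^6 4^m$, so $f$ has at most $m^6 4^m$ components.
\end{proof}
\end{thm}

In the classical language of real algebraic sets, we obtain the following:

\begin{cor}
Let $V \subseteq \R^p$ be a compact nonsingular real algebraic set of dimension $n$, with a Riemannian metric $\sum g_{ab} \, dx_a \, dx_b$ whose coefficients are regular functions. Then there is a biregular isometry from $V$ onto a nonsingular algebraic subset of $\R^N$ with its induced metric, where $N$ depends only on $n$.
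\begin{proof}
Apply Lemma~\ref{lem:model} to the functions $x_a$ and $g_{ab}$, and then apply Theorem~\ref{thm:poly}(2).
\end{proof}
\end{cor}

Averaging a polynomial map over a compact group does not leave the finite-dimensional setting. This gives an algebraic counterpart of the theorem of Moore and Schlafly \cite{MS}, this time without a bound on the dimension:

\begin{cor} \label{cor:equivariant}
Let $X$ be a scheme with $X(\R)$ compact. Let a compact Lie group $G$ act on $X$ in such a way that $\mathcal O(X)$ is a union of finite-dimensional continuous representations. Then every $G$-invariant metric $g$ on $X$ is induced by an equivariant closed embedding into an orthogonal representation of $G$.
\begin{proof}
Let $f$ be an isometric closed embedding, and let $W \subseteq \mathcal O(X)$ be the finite-dimensional span of the translates of its components. Using the Haar probability measure, put
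\[
B = \int_G \sum_i (\sigma f_i) \otimes (\sigma f_i) \, d\sigma \in W \otimes W.
\]
This is a $G$-invariant positive definite symmetric form on $W^*$. Hence $B = \sum_k w_k \otimes w_k$ for a basis $w = (w_k)$ of $W$, and $G$ acts by orthogonal matrices in this basis. The linear map $a \otimes b \mapsto da \, db$ sends the integrand to $g$ for every $\sigma$, so $|dw|^2 = g$. Since $W$ contains the $f_i$, the map $w$ is a closed embedding.
\end{proof}
\end{cor}

\subsection{Approximation of Smooth Immersions}

\begin{thm} \label{thm:approx}
In the setting of Theorem~\ref{thm:poly}(2), assume that $X$ is smooth at its real points, and let $u : X(\R) \to \R^q$ be a smooth isometric immersion. Then there are isometric closed embeddings $X \to \A^{q + 2N}$ whose restrictions to $X(\R)$ converge to $(u, 0)$ in the $C^\infty$ topology.
\begin{proof}
By Proposition~\ref{prp:sphere}, after replacing $m$ with $\bar m$, we may assume that $X \subseteq \Sph^{m-1}$ and $N = m^6 4^m$. Let $\tilde g$ be a lift of $g$ as in Lemma~\ref{lem:extend}. For small $\eta > 0$, the element $g - \eta g_0$ is a metric on $X$. By Theorem~\ref{thm:poly}, there is a closed embedding $w : X \to \A^N$ with $|dw|^2 = g - \eta g_0$.

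Extend $u$ to a smooth map on $\R^m$. By Lemma~\ref{lem:smooth division}, we can write $\tilde g - |du|^2 = \sum_j \psi_j \theta_j$, where the $\theta_j$ are the elements \eqref{eqn:relations} and the $\psi_j$ are smooth functions. Consider
\[
h^{(e)} = \tilde g - |du^{[e]}|^2 - \sum_j \psi_j^{[e]} \theta_j \in \Quad(\A^m).
\]
This has degree $O(e)$, and it restricts to $g - |du^{[e]}|^2$ on $X$. Since
\[
h^{(e)} = \big( |du|^2 - |du^{[e]}|^2 \big) + \sum_j (\psi_j - \psi_j^{[e]}) \, \theta_j,
\]
its norm is rapidly decreasing by Lemma~\ref{lem:norm} and Corollary~\ref{cor:truncate}. Hence the positive sequence
\[
\epsilon_e = \frac{\|h^{(e)}\|}{\eta\delta} + 2^{-e}
\]
is rapidly decreasing. Once $\epsilon_e < 1$, Theorem~\ref{thm:open} gives a tuple $v^{(e)}$ of at most $N$ polynomials with
\[
|dv^{(e)}|^2 = g_0 + \frac{1 - \epsilon_e}{\eta\epsilon_e} \, h^{(e)} \quad \text{in } \Quad(\Sph^{m-1}).
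\]
Define a closed embedding of $X$ by
\[
f^{(e)} = \big( \sqrt{1 - \epsilon_e} \, u^{[e]}, \ \sqrt{\epsilon_e} \, w, \ \sqrt{\eta\epsilon_e} \, v^{(e)} \big).
\]
In $\Quad(X)$ we have
\[
|df^{(e)}|^2 = (1 - \epsilon_e) \big( |du^{[e]}|^2 + h^{(e)} \big) + \epsilon_e \big( |dw|^2 + \eta g_0 \big) = g.
\]
The first block of $f^{(e)}$ tends to $u$ with all derivatives by Lemma~\ref{lem:norm}, and the second tends to zero. So does the third: by Theorem~\ref{thm:open}(2), each derivative of $v^{(e)}$ grows at most polynomially in $e$ on the real sphere, whereas $\sqrt{\epsilon_e}$ is rapidly decreasing.
\end{proof}
\end{thm}

\subsection{Nash Manifolds}

It remains to prove Theorem~\ref{thmX:nash}, which we restate:

\begin{thm} \label{thm:nash}
Let $g$ be a Nash Riemannian metric on a Nash manifold $M$ of dimension $n$, and let $K \subseteq M$ be compact. Then some open semialgebraic neighbourhood of $K$ has a Nash isometric embedding into $\R^N$, where $N = (2n+3)^6 \, 4^{2n+3}$.
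\end{thm}

We pass from Nash functions to polynomials by the Artin--Mazur theorem \cite[Theorem 8.4.4]{BCR}. It states that, given a connected Nash manifold of dimension $n$ and finitely many Nash functions on it, there is a Nash diffeomorphism onto an open semialgebraic subset of a nonsingular real algebraic set of dimension $n$ under which these functions become restrictions of polynomials.

\begin{lem} \label{lem:nash model}
In the setting of Theorem~\ref{thm:nash}, there are a smooth closed subscheme $Y \subseteq \A^{2n+1}$, a Nash diffeomorphism identifying $M$ with an open subset of $Y(\R)$, and a function $P \in \mathcal O(Y)$, such that
\begin{enumerate}
\item $g$ is the restriction of an element of $\Quad(Y)$, and
\item $P > 0$ on $K$, and $\{\xi \in Y(\R) : P(\xi) \geq 0\}$ is a compact subset of $M$.
\end{enumerate}
\begin{proof}
Suppose that $M \subseteq \R^p$. Composing $g$ with the orthogonal projections onto the tangent spaces of $M$, we can write $g = \sum g_{ab} \, dx_a \, dx_b$ with Nash coefficients. Apply the Artin--Mazur theorem to the functions $x_a$ and $g_{ab}$ on each of the finitely many components of $M$, and then apply Lemma~\ref{lem:model}. This gives $Y$ satisfying (1).

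Now let $x$ denote the coordinates of $\A^{2n+1}$, and choose $r$ with $|x| < r$ on $K$. The set $Y(\R) \setminus M$ is closed and disjoint from $K$. By the Weierstrass approximation theorem, there is a polynomial $P_0$ that is positive on $K$ and negative at all points of $Y(\R) \setminus M$ with $|x| \leq 2r$. For large $k$, the polynomial $P = P_0 - (|x|^2/r^2)^k$ is still positive on $K$, and it is negative wherever $|x| \geq 2r$. Since $P \leq P_0$, it satisfies (2).
\end{proof}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:nash}]
Let $Y$ and $P$ be as in Lemma~\ref{lem:nash model}, and regard $g$ as an element of $\Quad(Y)$. Choose $R > 0$ such that $|x|^2 + P^3 < R^2$ on the compact set $\{P \geq 0\} \subseteq Y(\R)$. Let $X \subseteq Y \times \A^2$ be the closed subscheme defined by
\[
t^2 = P^3, \qquad |x|^2 + t^2 + w^2 = R^2,
\]
where $t, w$ are the coordinates of $\A^2$. After dividing all coordinates by $R$, it is a closed subscheme of $\Sph^{2n+2}$. We claim that
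\[
g' = g + dt^2 - \tfrac94 P \, dP^2
\]
is a metric on $X$.

Let $(\xi, t, w)$ be a real point of $X$. Then $P(\xi) \geq 0$, so $\xi \in M$ and $w \neq 0$. By the second equation, forgetting $w$ identifies the tangent space of $X$ at this point with a subspace of $\Tan_\xi M \oplus \R \partial_t$. If $P(\xi) = 0$, then $g'$ equals $g + dt^2$ at this point, and this is positive definite. If $P(\xi) > 0$, then $t \neq 0$, and the relation $2t \, dt = 3P^2 dP$ shows that the tangent space injects into $\Tan_\xi M$. It also shows that $dt^2 = \frac94 P \, dP^2$ on the tangent space, so $g'$ equals $g$ there. This proves the claim.

By Theorem~\ref{thm:poly}(1) with $m = 2n+3$, there is a closed embedding $f : X \to \A^N$ with $|df|^2 = g'$. On the neighbourhood $\{P > 0\} \subseteq M$ of $K$, consider the Nash map
\[
j = \Big( x, \ P^{3/2}, \ \sqrt{R^2 - |x|^2 - P^3} \Big).
\]
It is an embedding with image in $X(\R)$, and the computation above gives $j^* g' = g$. Therefore $f \circ j$ is a Nash isometric embedding.
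\end{proof}

\begin{rmk}
If $M$ is compact and $K = M$, then the scheme $X$ in this proof is smooth at its real points, and $X(\R)$ is a disjoint union of four isometric copies of $M$. Theorem~\ref{thm:approx} therefore shows that every smooth isometric immersion of $M$ into Euclidean space is a $C^\infty$-limit of Nash isometric embeddings, after adding a number of dimensions that depends only on $n$.
\end{rmk}

\appendix
\section{Volume Growth} \label{S:growth}

The following standard estimate explains the compactness hypotheses in our theorems.

\begin{lem} \label{lem:growth}
Suppose that a Nash manifold $M$ of dimension $n$ with a Riemannian metric has a Nash isometric immersion $f : M \to \R^N$. Then there is a constant $C$ such that every ball of radius $r$ in $M$ has volume at most $C r^n$.
\begin{proof}
For each set $J$ of $n$ indices, let $f_J : M \to \R^n$ be the corresponding projection of $f$. By Hardt's triviality theorem \cite[Theorem 9.3.2]{BCR}, the fibres of a continuous semialgebraic map have a bounded number of connected components. Hence there is a $c$ such that every fibre of every $f_J$ contains at most $c$ points at which $f_J$ is a local diffeomorphism.

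Since $f$ does not increase lengths, $f_J$ sends a ball of radius $r$ into a cube of side $2r$. By the area formula, the integral of the absolute Jacobian of $f_J$ over the ball is at most $c(2r)^n$. By the Cauchy--Binet formula, the volume density of $M$ is at most the sum of these absolute Jacobians, so we may take $C = 2^n c \binom{N}{n}$.
\end{proof}
\end{lem}

\begin{exa} \label{exa:hyperbolic}
The tensor $dx^2 + dy^2 - dz^2$ is a metric on the smooth affine surface $x^2 + y^2 - z^2 = -1$, and each of the two components of the real locus is a hyperbolic plane. Balls in the hyperbolic plane have exponentially growing area. By Lemma~\ref{lem:growth}, neither component has a Nash isometric immersion into any Euclidean space, although Theorem~\ref{thm:nash} applies to each of its balls.
\end{exa}

\end{document}
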